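\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Gbb}{\mathbb{G}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Qbb}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Dscr}{\mathscr{D}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\Conn}{\mathbf{Conn}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ebf}{\mathbf{e}}
\newcommand{\smin}{\smallsetminus}
\renewcommand{\bar}{\overline}
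\renewcommand{\tilde}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{maintheorem*}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Anabelian geometry of differential fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a smooth affine variety of dimension at least two over an algebraically closed field of characteristic zero is determined, as a scheme, by a metabelian quotient of its differential fundamental group.
  As an application, we obtain the absolute Galois group of $\Qbb$ from the symmetries of these groups on a diagram of two varieties and three maps.
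\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Anabelian geometry asks which varieties can be recovered from their fundamental groups.
Over number fields there are now many examples: hyperbolic curves (Nakamura, Tamagawa, Mochizuki~\cite{Mochizuki}), suitable small open subsets of smooth varieties (Schmidt--Stix~\cite{SchmidtStix}), and hyperbolic polycurves of every dimension (Carlson~\cite{Carlson}).
All of these results use the Galois action.
Over an \emph{algebraically closed} field $k$ of characteristic zero, the \'etale fundamental group is a topological invariant.
It does not see moduli, and it is trivial for $\Abb^{n}$.

A smooth connected $k$-variety $X$ has another fundamental group, which is much larger.
This is the \emph{differential fundamental group} $\Pi_{X}$ of Katz~\cite{Katz}, the Tannakian group of the category $\Conn(X)$ of all vector bundles on $X$ with integrable connection.
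No regularity is required at infinity.
Irregular singularities are the characteristic zero counterpart of wild ramification, and Achinger~\cite{Achinger} has asked whether wild ramification makes affine varieties of positive characteristic anabelian in a very strong sense.
We consider the corresponding problem in characteristic zero:
\[ \textit{Does the group $\Pi_{X}$ determine the smooth affine variety $X$?} \]

For curves the answer is no.
Connections on a complex affine curve are classified by their monodromy and Stokes data~\cite{Malgrange}, and so $\Pi_{X}$ depends only on the genus and the number of punctures.
In the same vein, Bachmayr--Harbater--Hartmann--Wibmer~\cite{BHHW} showed that the absolute differential Galois group of $\Cbb(t)$ is free.
We show that the answer is \emph{yes} in every higher dimension, with no hyperbolicity assumption on $X$.

\subsection{Connections with Bogomolov's program and the I/OM}
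The same dichotomy between curves and higher dimensions appears in Bogomolov's program~\cite{Bogomolov}.
Its aim is to recover a function field of transcendence degree at least two over an algebraically closed field from its pro-$\ell$ abelian-by-central Galois group.
After work of Bogomolov--Tschinkel and of Pop, a proof over all such base fields has been given in~\cite{OpenAIBP}.

A closely related question, due to Ihara and Oda--Matsumoto (the I/OM), is to describe $\Gal(\Qbar|\Qbb)$ as the automorphism group of the geometric fundamental group functor on a category of varieties.
Pop~\cite{Pop} obtained such descriptions from the open subsets of a surface, and Pop--Topaz~\cite{PopTopaz} from complements of line arrangements.
In these results, as in Bogomolov's program, one removes \emph{infinitely many} divisors from a variety.
With differential fundamental groups, nothing has to be removed.

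\subsection{The group $\Pi^{m}_{X}$}
Let $\Pi^{a}_{X}$ be the largest diagonalizable quotient of $\Pi_{X}$, and let $\Pi^{m}_{X}$ be the largest quotient which is an extension of $\Pi^{a}_{X}$ by a commutative unipotent group.
The metabelian group $\Pi^{m}_{X}$ records only the connections of rank one and the extensions between them.
The following is a consequence of Theorem~\ref{maintheorem:general} below, which also treats open homomorphisms.

\begin{maintheorem*}
  Let $X$ and $Y$ be smooth connected affine varieties over an algebraically closed field $k$ of characteristic zero, with $\dim X \ge 2$.
  Then the $k$-groups $\Pi^{m}_{X}$ and $\Pi^{m}_{Y}$ are isomorphic if and only if $X$ and $Y$ are isomorphic as schemes.
  In particular, $\Pi_{X} \cong \Pi_{Y}$ implies $X \cong Y$.
\end{maintheorem*}

The isomorphism of schemes may act nontrivially on $k$, even though the isomorphism of groups is $k$-linear.
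This leads to a form of the I/OM for a \emph{finite} diagram.
Let $\Dscr$ consist of the three maps
\[ x,\ y,\ xy : \Abb^{2} \longrightarrow \Abb^{1}. \]
For $k = \Qbar$, Theorem~\ref{maintheorem:iom} shows that the automorphisms of $\Pi^{a}_{\Dscr}$ which lift to the groups $\Pi^{m}$ form the group $\Qbar^{\times} \rtimes \Gal(\Qbar|\Qbb)$.
This is a statement about differential fundamental groups, and it makes no claim about the \'etale I/OM or the Grothendieck--Teichm\"uller group.

\subsection{Strategy of proof}
A regular function $f$ on $X$ defines a character $\ebf(f) = (\Ocal_{X}, d + df)$ of $\Pi_{X}$.
We follow these characters through a homomorphism of fundamental groups in four steps.
\begin{enumerate}
  \item We show that a character whose $\HH^{1}$ is large comes from a curve. The threshold depends only on the variety. This is the local theory.
  \item We deduce that the images of the characters $\ebf(P(f))$, for fixed $f$ and $P \in k[t]$, all come from a single curve. Comparing different curves, we attach to each $f$ an exact form $\delta f$ on the second variety.
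  \item We write $\delta(f^{2}) = 2\mu(f) \cdot \delta f$ and prove that $\mu$ is a ring homomorphism, and that $\delta$ is a constant multiple of $d \circ \mu$.
  \item We show that the image of $\ebf(f)$ has no further regular singular factor.
\end{enumerate}

\subsection{Comparison with earlier methods}
Step (1) is a theorem of Castelnuovo--de Franchis type.
For local systems of rank one, hence for regular connections, such theorems are due to Green--Lazarsfeld, Beauville and Arapura; see~\cite{Arapura}.
For the characters $\ebf(f)$ on $\Abb^{n}$, the cohomology was computed by Dimca--Saito~\cite{DimcaSaito}.
We need arbitrary characters, because we do not know in advance that the image of $\ebf(f)$ is of either kind.
Our proof uses the topological description of de Rham cohomology due to Sabbah~\cite{Sabbah} and Hien~\cite{Hien}.
It also uses the familiar principle that sufficiently many polar parts along divisors with trivial normal bundle produce a fibration; compare Totaro~\cite{Totaro}.

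Step (3) is an additive analogue of the reconstruction of a field from its multiplicative group and the relation of algebraic dependence, due to Bogomolov--Tschinkel~\cite{BogomolovTschinkel}.
Derivations are used for a reconstruction of this kind, in positive characteristic, in~\cite{OpenAIp}.
Twice we compare coefficients along a dependent triple $f$, $g$, $f+g$.
This device comes from the fundamental theorem of projective geometry~\cite{Artin}, and it is used for dependent triples of hyperplanes in~\cite[\S 6]{PopTopaz}.
The formulation of Theorem~\ref{maintheorem:iom}, in which a few projections to a curve rigidify a surface, follows~\cite{Pop} and~\cite{PopTopaz}.

\section{Preparation and results}

All base fields are algebraically closed of characteristic zero.
A \emph{variety} is smooth, connected, quasi-projective and of positive dimension.
In this section and the next two, $X$ is a variety over $k$ with function field $K$.
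A \emph{model} of $X$ is a smooth projective variety with function field $K$.

\subsection{Characters}\label{subsec:characters}
Let $\Ch(X)$ be the group of isomorphism classes of line bundles on $X$ with integrable connection.
We write it additively and call its elements \emph{characters}.
For $\chi \in \Ch(X)$, put
\[ h(\chi) := \dim_{k} \HH^{1}_{\dR}(X,\chi). \]
This number is finite and does not change when $k$ is enlarged.

If $s$ is a nonzero rational section of $\chi$, then $\nabla s = \omega \otimes s$ for a closed rational form $\omega$, and we say that $\omega$ \emph{represents} $\chi$.
The form $\omega$ is unique modulo $\dlog K^{\times}$.
Along a prime divisor of $X$ it has at most a logarithmic pole, and its residue is the order of $s$, an integer.
In particular a rational horizontal section has neither zeros nor poles on $X$, so $\omega$ determines $\chi$.

For $f \in \Ocal(X)$, let $\ebf(f)$ be the character $(\Ocal_{X}, d+df)$.
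These \emph{exponential characters} form a subgroup $\Ex(X) \subset \Ch(X)$, and $\ebf$ induces an isomorphism $\Ocal(X)/k \cong \Ex(X)$ (see Fact~\ref{fact:irr}).
On affine space, line bundles are trivial and closed forms are exact, so $\Ch(\Abb^{n}) = \Ex(\Abb^{n})$.

\subsection{Pencils}
A \emph{pencil} on $X$ is a subfield $F \subset K$ of transcendence degree one over $k$ which is algebraically closed in $K$.
Each nonconstant $g \in K$ belongs to a unique pencil, namely $\{ a \in K \ | \ da \wedge dg = 0 \}$.
We write $C_{F}$ for the smooth projective curve with function field $F$, and $\pi_{F}$ for the rational map from $X$ to $C_{F}$.

Let $\Ch_{F}(X)$ be the subgroup of characters which are represented by a form in $\Omega_{F} := \Omega^{1}_{F|k}$.
We say that such characters \emph{lie in} $F$.
A closed form $a \, dg$ satisfies $da \wedge dg = 0$.
Hence the character represented by $\omega$ lies in some pencil if and only if
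\begin{equation}\label{eqn:in-pencil}
  (\omega + \dlog u) \wedge dg = 0 \quad \text{for some } u \in K^{\times},\ g \in K \smin k,
\end{equation}
and it then lies in the pencil of $g$.

We will use Bertini's theorem in the following form, known as the Zariski--Matsusaka lemma; see~\cite[\S 10.5]{FriedJarden}.

\begin{fact}\label{fact:bertini}
  If $f,g \in K$ are algebraically independent over $k$, then $k(f+cg)$ is a pencil for all but finitely many $c \in k$.
\end{fact}

\subsection{Fundamental groups}
Let $\Pi_{X}$ be the Tannakian group of $\Conn(X)$ at some base point.
It is an affine group scheme over $k$ with character group $\Ch(X)$.
For each character $\chi$ one has $\HH^{1}(\Pi_{X},\chi) = \HH^{1}_{\dR}(X,\chi)$, as both sides classify extensions of the trivial connection by $\chi$.
Let $\Pi^{a}_{X}$ be the diagonalizable group with character group $\Ch(X)$, let $N$ be the kernel of $\Pi_{X} \to \Pi^{a}_{X}$, and let $U$ be the largest commutative unipotent quotient of $N$.
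We put $\Pi^{m}_{X} := \Pi_{X}/\ker(N \to U)$.
The next fact says that $\Pi^{m}_{X}$ carries exactly the same information as the pair $(\Ch(X),h)$.

\begin{fact}\label{fact:groups}
  Let $X$ and $Y$ be varieties over $k$.
  \begin{enumerate}
    \item An isomorphism $\Ch(X) \to \Ch(Y)$ comes from an isomorphism $\Pi^{m}_{Y} \to \Pi^{m}_{X}$ if and only if it preserves $h$.
    \item If $\alpha : \Ch(X) \to \Ch(Y)$ comes from a homomorphism $\Pi_{Y} \to \Pi_{X}$ or $\Pi^{m}_{Y} \to \Pi^{m}_{X}$ whose image has finite index, then $h(\alpha\chi) \ge h(\chi)$ for all $\chi$.
  \end{enumerate}
\end{fact}
\begin{proof}
  Write $\Gbb_{a}(\chi)$ for the additive group with $\Pi^{a}_{X}$ acting through $\chi$.
  A diagonalizable group has no higher cohomology, so inflation and restriction give
  \[ \HH^{1}(\Pi_{X},\chi) = \Hom_{\Pi^{a}_{X}}(U,\Gbb_{a}(\chi)) = \HH^{1}(\Pi^{m}_{X},\chi). \]
  Therefore $U \cong \prod_{\chi} \Gbb_{a}(\chi)^{h(\chi)}$.
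  The $U$-torsor $\Pi^{m}_{X} \to \Pi^{a}_{X}$ is trivial since its base is affine, and $\HH^{2}(\Pi^{a}_{X},U) = 0$.
  Thus $\Pi^{m}_{X} \cong U \rtimes \Pi^{a}_{X}$, which gives (1).
  Assertion (2) holds because inflation is injective on $\HH^{1}$, and in characteristic zero so is restriction to a subgroup of finite index.
\end{proof}

For the diagram $\Dscr$ of the introduction, let $\Aut^{m}(\Pi^{a}_{\Dscr})$ be the group of pairs
\[ (\alpha_{1},\alpha_{2}) \in \Aut(\Ch(\Abb^{1})) \times \Aut(\Ch(\Abb^{2})) \]
which are compatible with pullback along $x$, $y$ and $xy$, and such that each $\alpha_{i}$ comes from an automorphism of $\Pi^{m}_{\Abb^{i}}$.

\subsection{Main results}

\begin{maintheorem}\label{maintheorem:general}
  Let $X$ be a variety over $k$ and $Y$ a variety over $k'$.
  \begin{enumerate}
    \item Let $\alpha : \Ex(X) \to \Ch(Y)$ be a homomorphism with $h(\alpha\chi) \ge h(\chi)$ for all $\chi$.
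    Assume that its image is not contained in $\Ch_{F}(Y)$ for any pencil $F$.
    Then there is a unique pair $(\mu,c)$, consisting of a ring homomorphism $\mu : \Ocal(X) \to \Ocal(Y)$ with $\mu^{-1}(k') = k$ and a constant $c \in k'^{\times}$, such that
    \begin{equation}\label{eqn:main}
      \alpha(\ebf(f)) = \ebf(c \cdot \mu(f)) \quad \text{for all } f \in \Ocal(X).
    \end{equation}
    \item Assume that $\Ocal(X)$ contains two elements which are algebraically independent over $k$.
    Then every isomorphism $\alpha : \Ch(X) \to \Ch(Y)$ which preserves $h$ satisfies~\eqref{eqn:main} for a unique such pair $(\mu,c)$, and $\mu$ is an isomorphism.
  \end{enumerate}
\end{maintheorem}

By Fact~\ref{fact:groups}, part (1) applies to open homomorphisms of fundamental groups and part (2) to isomorphisms.
The maps $\alpha$ are only assumed to be additive.
Since the varieties need not be affine, part (2) also recovers a normal affine variety of dimension at least two from the group $\Pi^{m}$ of its smooth locus.
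The theorem describes $\alpha$ on exponential characters; we do not claim that a tensor equivalence is a pullback functor on all connections.

\begin{maintheorem}\label{maintheorem:iom}
  Let $(c,\sigma) \in k^{\times} \rtimes \Aut(k)$ act on $\Ch(\Abb^{n})$ by $\ebf(f) \mapsto \ebf(c \cdot \sigma f)$, where $\sigma$ acts on the coefficients of $f$.
  This defines an isomorphism
  \[ k^{\times} \rtimes \Aut(k) \longrightarrow \Aut^{m}(\Pi^{a}_{\Dscr}). \]
  In particular, for $k = \Qbar$, the quotient of $\Aut^{m}(\Pi^{a}_{\Dscr})$ by its largest divisible subgroup is $\Gal(\Qbar|\Qbb)$.
\end{maintheorem}

\section{Cohomology}

\subsection{Irregularity}
Let $\Lambda_{X}$ be the $k$-span of $\dlog K^{\times}$ in the space of rational $1$-forms.
Let $D$ be a prime divisor on a model of $X$, with local equation $t$.
For a rational $1$-form $\omega$, define $\irr_{D}(\omega)$ to be the least $n \ge 0$ such that $t^{n}\omega$ is a section of $\Omega^{1}(\log D)$ at the generic point of $D$.
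We call $\omega$ \emph{irregular along} $D$ if this number is positive.
The divisor $D$ is \emph{vertical} for a pencil $F$ if $\pi_{F}$ maps it to a point.

\begin{fact}\label{fact:irr}
  The following hold.
  \begin{enumerate}
    \item For $g \in K$, the number $\irr_{D}(dg)$ is the order of the pole of $g$ along $D$. The number $\irr_{D}(\omega)$ depends only on $\omega$ modulo $\Lambda_{X}$. In particular, $dK \cap \Lambda_{X} = 0$.
    \item Let $\omega \in \Omega_{F}$. If $D$ lies over $z \in C_{F}$ with multiplicity $m$, then $\irr_{D}(\omega) = m \cdot \irr_{z}(\omega)$. If $D$ is not vertical, then $\irr_{D}(\omega) = 0$.
    \item On a model where $\pi_{F}$ is a morphism, its fibers are connected, and a rational function all of whose poles are vertical belongs to $F$.
  \end{enumerate}
\end{fact}
\begin{proof}
  Let $v \in K^{\times}$ have order $m$ along $D$.
  Then $\dlog v$ is a section of $\Omega^{1}(\log D)$ with residue $m$, so it is part of a basis if $m \ne 0$.
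  This gives (1) and (2).
  Assertion (3) follows from Stein factorization, as $F$ is algebraically closed in $K$.
\end{proof}

For $\omega \in \Omega_{F}$, put $\irr(\omega) := \sum_{z \in C_{F}} \irr_{z}(\omega)$.
Thus for $g \in F \smin k$ one has $\irr(dg) = [F:k(g)]$.

\begin{lemma}\label{lemma:unique-pencil}
  Let $\omega_{1} \in \Omega_{F_{1}}$ and $\omega_{2} \in \Omega_{F_{2}}$ be congruent modulo $\Lambda_{X}$.
  Then $\irr(\omega_{1}) = \irr(\omega_{2})$, and if this number is positive then $F_{1} = F_{2}$.
\end{lemma}
\begin{proof}
  Choose a model on which $\pi_{F_{1}}$ and $\pi_{F_{2}}$ are morphisms.
  If $F_{1} = F_{2}$, apply Fact~\ref{fact:irr}.
  If $F_{1} \ne F_{2}$, the model maps onto $C_{F_{1}} \times C_{F_{2}}$.
  So every fiber of $\pi_{F_{1}}$ has a component $D$ which is not vertical for $F_{2}$, and there $\irr_{D}(\omega_{1}) = \irr_{D}(\omega_{2}) = 0$.
  Hence $\irr(\omega_{1}) = 0$, and likewise $\irr(\omega_{2}) = 0$.
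\end{proof}

Consequently, a character $\chi$ which lies in a pencil has a well-defined irregularity $\irr(\chi)$, and the pencil is unique if $\irr(\chi) > 0$.
On each group $\Ch_{F}(X)$, one has $\irr(\chi_{1} \pm \chi_{2}) \le \irr(\chi_{1}) + \irr(\chi_{2})$.

\subsection{Characters in a pencil}

\begin{lemma}\label{lemma:lower-bound}
  For every pencil $F$ there is a constant $b_{F}$ such that $h(\chi) \ge \irr(\chi) - b_{F}$ for all $\chi \in \Ch_{F}(X)$.
\end{lemma}
\begin{proof}
  Fix dense open subsets $X^{\circ} \subset X$ and $C^{\circ} \subset C_{F}$, with $C^{\circ}$ affine, such that $\pi := \pi_{F}$ is a smooth surjective morphism $X^{\circ} \to C^{\circ}$.
  Let $\omega \in \Omega_{F}$ represent $\chi$.
  By \S\ref{subsec:characters}, it has on $C^{\circ}$ at most simple poles, with integer residues.
  So it represents a character $\chi_{0}$ of $C^{\circ}$, by means of a rational section $s$, and $\pi^{*}\chi_{0} = \chi|_{X^{\circ}}$.

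  The map $\HH^{1}_{\dR}(C^{\circ},\chi_{0}) \to \HH^{1}_{\dR}(X^{\circ},\chi)$ is injective.
  Indeed, a class in the source is given by a global twisted form $\eta \otimes s$ with $\eta \in \Omega_{F}$.
  If it dies on $X^{\circ}$, then $\eta = da + a\omega$ for a section $as$ over $X^{\circ}$.
  This equation forces $a \in F$, and then $as$ is regular on $C^{\circ}$ because $\pi$ is surjective.

  By Deligne's index formula~\cite[II.6.21]{Deligne}, the Euler characteristic of $\HH^{*}_{\dR}(C^{\circ},\chi_{0})$ is that of $C^{\circ}$ minus $\irr(\omega)$.
  Hence $\dim \HH^{1}_{\dR}(X^{\circ},\chi) \ge \irr(\chi) - 1$.
  By the Gysin sequence, this dimension exceeds $h(\chi)$ by at most the number of divisorial components of $X \smin X^{\circ}$.
\end{proof}

\subsection{The real blow-up}\label{subsec:blow-up}
In this subsection $k = \Cbb$, and we fix $\chi \in \Ch(X)$.
Choose a smooth projective compactification $\bar X$ whose boundary $B$ has simple normal crossings, and extend the line bundle of $\chi$ to $\bar X$.
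On a small polydisc where $B = \{x_{1} \cdots x_{s} = 0\}$, Laurent expansion shows that the connection form in a local frame is
\[ d\varphi + \textstyle\sum_{i} c_{i} \dlog x_{i}, \qquad c_{i} \in \Cbb, \]
with $\varphi$ meromorphic with poles in $B$.
The function $\varphi$ is well defined modulo holomorphic functions.

The fractional ideals $\Ocal + \Ocal\varphi$ therefore glue to a coherent sheaf, which is algebraic by GAGA.
By Hironaka's theorem we may blow up over $B$ to make it invertible.
Then, near each point, either $\varphi$ is holomorphic, or $1/\varphi$ is holomorphic and vanishes at that point.
In the second case, after absorbing a unit into one of the coordinates, we have
\begin{equation}\label{eqn:monomial}
  \varphi = x_{1}^{-a_{1}} \cdots x_{s}^{-a_{s}}, \qquad a_{i} \ge 0 \text{ not all zero}.
\end{equation}
Let $P \subset B$ be the polar locus of $\varphi$, and let $P_{j}$ be its connected components.

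Let $\tilde X \to \bar X$ be the real oriented blow-up of the components of $B$, given locally by polar coordinates for $x_{1},\ldots,x_{s}$.
It is a compact manifold with corners, with interior $X$.
The local system $\Lcal$ of horizontal sections of $\chi$ extends to $\tilde X$.
Let $T$ and $T_{j}$ be the preimages of $P$ and $P_{j}$; each $T_{j}$ is compact and path connected.
By~\eqref{eqn:monomial}, the functions $\varphi/|\varphi|$ extend continuously to the boundary and define a map
\[ \theta : T \longrightarrow S^{1} \]
which does not depend on the local choices of $\varphi$.
Put $Z := \{ z \in T \ | \ \operatorname{Re}\theta(z) \le 0 \}$.

The horizontal sections are locally the multiples of $e^{-\varphi} \prod x_{i}^{-c_{i}}$.
They have moderate growth near a point of $\tilde X$ exactly when that point is not in $Z$.
For connections of the above local form, the de Rham complex on $\tilde X$ with moderate growth computes $\HH^{*}_{\dR}(X,\chi)$, and its cohomology sheaves vanish in positive degrees; see~\cite[Chapters 8 and 12]{Sabbah} and~\cite{Hien}.
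We use this theorem in the following form.

\begin{fact}\label{fact:comparison}
  One has $\HH^{i}_{\dR}(X,\chi) \cong \HH^{i}(\tilde X, Z; \Lcal)$ for all $i$.
\end{fact}

\begin{lemma}\label{lemma:flow}
  There is a flow $(\gamma_{t})$ on $\tilde X$ which preserves each $T_{j}$ and satisfies $\theta \circ \gamma_{t} = e^{it} \cdot \theta$ on $T$.
\end{lemma}
\begin{proof}
  In a chart where~\eqref{eqn:monomial} holds, choose $\nu$ with $a_{\nu} > 0$ and take the vector field $-a_{\nu}^{-1} \, \partial/\partial (\arg x_{\nu})$.
  In charts which miss $T$, take the zero field.
  These fields are tangent to all boundary strata, and along $T$ they differentiate $\arg \theta$ to $1$.
  Both properties survive gluing by a partition of unity.
  The resulting field is complete because $\tilde X$ is compact.
\end{proof}

\begin{lemma}\label{lemma:scaling}
  Over any base field $k$, one has $h(\ebf(cf)) = h(\ebf(f))$ for all $f \in \Ocal(X)$ and $c \in k^{\times}$.
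\end{lemma}
\begin{proof}
  The data are defined over a countable field, so we may take $k = \Cbb$.
  The same $\tilde X$ serves for both characters, and $\Lcal$ is constant for both.
  The flow of Lemma~\ref{lemma:flow} carries one of the two sets $Z$ to the other.
  Now apply Fact~\ref{fact:comparison}.
\end{proof}

\section{The local theory}

In this section we show that the function $h$ detects pencils, and we study how two different pencils interact.

\subsection{The main local theorem}
The following is a converse to Lemma~\ref{lemma:lower-bound}.
It is essential that the constant does not depend on the character, although the compactification of \S\ref{subsec:blow-up} does.

\begin{theorem}\label{theorem:local}
  There is a constant $b_{X}$ such that every $\chi \in \Ch(X)$ with $h(\chi) > b_{X}$ lies in a pencil and satisfies $\irr(\chi) \ge h(\chi) - b_{X}$.
\end{theorem}

We first reduce to $k = \Cbb$.
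Descend $X$ to a variety $X_{0}$ over a countable algebraically closed subfield $k_{0}$, and fix an embedding $k_{0} \subset \Cbb$.
A given $\chi$ is defined over a countable algebraically closed field $k_{1} \supset k_{0}$, and the embedding extends to $k_{1}$.
A solution of~\eqref{eqn:in-pencil} over $\Cbb$ specializes to one over $k_{1}$, and neither $h$ nor $\irr$ changes when the base field is enlarged.
So a constant which works for $X_{0} \otimes \Cbb$ works for $X$.

Now let $k = \Cbb$.
Let $n$ be the least number of generators of the topological fundamental group of $X$.
Let $q := \dim \HH^{1}(\bar X,\Ocal)$, which is the same for all models $\bar X$.
We will prove the theorem with
\[ b_{X} := n + q. \]
Fix $\chi$ with $h(\chi) > b_{X}$, and use the notation of \S\ref{subsec:blow-up}.

\subsection{Roots of the polar part}
The map $\theta$ is nontrivial on $\pi_{1}(T_{j})$, as one sees on a fiber of $T_{j} \to P_{j}$.
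Let $r_{j}$ be the index of its image in $\pi_{1}(S^{1})$.
Then $\theta = \rho_{j}^{r_{j}}$ on $T_{j}$, for a continuous map $\rho_{j} : T_{j} \to S^{1}$ which is surjective on fundamental groups.

By Lemma~\ref{lemma:flow}, the map $\rho_{j}$ is a locally trivial fibration, so its fibers are connected.
The flow permutes these fibers transitively.
Hence $\Lcal$ is trivial either on all of them or on none of them.
Let $J$ be the set of indices $j$ for which it is trivial, and put $r := \sum_{j \in J} r_{j}$.

The set $Z \cap T_{j}$ is the preimage under $\rho_{j}$ of $r_{j}$ disjoint closed arcs.
Therefore $\dim \HH^{0}(Z,\Lcal) = r$.
We also have $\dim \HH^{1}(\tilde X,\Lcal) \le n$, since a cocycle is determined by its values on generators.
By Fact~\ref{fact:comparison} and the exact sequence of the pair $(\tilde X,Z)$, we get $h(\chi) \le r + n$, that is,
\begin{equation}\label{eqn:r-bound}
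  r - q \ \ge\ h(\chi) - b_{X} \ >\ 0.
\end{equation}

Consider a chart as in~\eqref{eqn:monomial}, centered at a point of $P_{j}$.
The map $\theta$ has degree $-a_{i}$ on the $i$-th coordinate circle over the center, so $r_{j}$ divides every $a_{i}$.
Thus $\varphi$ has meromorphic $r_{j}$-th roots on the chart.
Let $\psi_{j}$ be the unique root for which $\psi_{j}/|\psi_{j}|$ extends to $\rho_{j}$ on the boundary.

If $\varphi$ is replaced by $\varphi + w$ with $w$ holomorphic, then $\psi_{j}$ is multiplied by $(1 + w/\varphi)^{1/r_{j}}$.
For $1 \le i \le r_{j}$, this changes $\psi_{j}^{i}$ by a holomorphic multiple of $\psi_{j}^{i}/\varphi$, which is holomorphic.
So $\psi_{j}^{i}$ has a \emph{globally defined} polar part along $P_{j}$.
It is a section of $\Ocal(I)/\Ocal$, where $I$ is the polar divisor of $\varphi$.

The $r$ polar parts obtained from $j \in J$ and $1 \le i \le r_{j}$ are linearly independent.
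The obstruction to realizing a linear combination of them by a global section of $\Ocal(I)$ lies in $\HH^{1}(\bar X,\Ocal)$.
By~\eqref{eqn:r-bound} and GAGA, we obtain the following.

\begin{lemma}\label{lemma:functions}
  Let $G \subset \HH^{0}(\bar X,\Ocal(I))$ be the space of rational functions whose polar part is a linear combination of those of the $\psi_{j}^{i}$, for $j \in J$ and $1 \le i \le r_{j}$.
  Then $\dim G/\Cbb \ge h(\chi) - b_{X} > 0$.
\end{lemma}

\subsection{Construction of the pencil}
Choose a nonconstant $g \in G$, and let $F$ be its pencil.
For each $j$ there are two possibilities.
Either $g$ is holomorphic near $P_{j}$, and then it is constant on $P_{j}$.
Or $j \in J$, and locally along $P_{j}$ one has
\[ g = c \cdot \psi_{j}^{i} \cdot (1 + \varepsilon), \]
where $c \in \Cbb^{\times}$ and $i \ge 1$ depend only on $j$, and $\varepsilon$ is holomorphic and vanishes on $P_{j}$.
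Thus $g$ is a morphism $\bar X \to \Pbb^{1}$ which maps $P$ to a finite set.

Moreover, $g$ lifts to a continuous map $\tilde g$ from $\tilde X$ to the real blow-up of $\Pbb^{1}$ at $\infty$.
The fiber of $\tilde g$ over a boundary point is a finite disjoint union of fibers of maps $\rho_{j}$ with $j \in J$.
So $\Lcal$ is trivial on this compact set, hence on a neighborhood of it.
As $\tilde X$ is compact, it follows that $\Lcal$ is trivial on $X_{t} := X \cap g^{-1}(t)$ for all $t$ in a nonempty open subset of $\Cbb$.

Choose such a $t$ which is transcendental over a countable field of definition of $X$, $\chi$ and $g$, and which is not in $g(P)$.
The fiber $X_{t}$ is smooth and nonempty.
Its closure avoids $P$, so the restriction of $\chi$ to $X_{t}$ has regular singularities.
A regular connection with trivial monodromy is trivial~\cite[II.5.9]{Deligne}.
Since $X_{t}$ is a base change of the generic fiber of $g$, and horizontal sections commute with extension of the base field, $\chi$ has a nonzero rational section which is horizontal along the fibers of $g$.
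The corresponding form $\omega$ satisfies $\omega \wedge dg = 0$.
Hence $\omega \in \Omega_{F}$, and $\chi$ lies in $F$.

It remains to bound $\irr(\chi)$.
The components of $P$ are vertical for $F$, so $G \subset F$ by Fact~\ref{fact:irr}(3).
The multiplicity of a prime divisor $D$ in $I$ is $\irr_{D}(\omega)$.
By Fact~\ref{fact:irr}(2), the poles on $C_{F}$ of the elements of $G$ are therefore bounded by the divisor $\sum_{z} \irr_{z}(\omega) \cdot z$, which has degree $\irr(\chi)$.
So $\dim G/\Cbb \le \irr(\chi)$.
Together with Lemma~\ref{lemma:functions}, this proves Theorem~\ref{theorem:local}.

\subsection{Two pencils}

\begin{lemma}\label{lemma:two-pencils}
  Let $F_{1} \ne F_{2}$ be pencils.
  For $i = 1,2$, let $\chi_{i}$ be a character represented by $\omega_{i} \in \Omega_{F_{i}}$, with $\irr(\chi_{i}) > 0$.
  Suppose that $\chi_{1} + n\chi_{2}$ lies in a pencil for all but finitely many $n \in \Zbb$.
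  Then the following hold.
  \begin{enumerate}
    \item There are $g_{i} \in F_{i}$ with $\omega_{i} \equiv dg_{i}$ modulo $\Lambda_{X}$.
    \item One has $\irr(\chi_{1} + n\chi_{2}) = 1$ for all but finitely many $n$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Work on a model where $\pi_{F_{1}}$ and $\pi_{F_{2}}$ are morphisms.
  Let $\Phi_{i}$ be the fiber of $\pi_{F_{i}}$ over a point where $\omega_{i}$ is irregular.
  Then $\omega_{i}$ is irregular along every component of $\Phi_{i}$.
  For each component of $\Phi_{1} \cup \Phi_{2}$, there is at most one $n$ such that $\omega_{1} + n\omega_{2}$ is not irregular along it.
  Discard these $n$, and those for which $\chi_{1} + n\chi_{2}$ lies in no pencil.
  For the remaining $n$, let $E_{n}$ be the pencil in which it lies.
  By Fact~\ref{fact:irr}, all components of $\Phi_{1}$ and $\Phi_{2}$ are vertical for $E_{n}$.

  We claim that $C_{E_{n}}$ has genus zero.
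  Otherwise $\pi_{E_{n}}$ is a morphism, since our model is smooth.
  It then maps each of the connected sets $\Phi_{1}$, $\Phi_{2}$ to a point.
  Choose a nonconstant $a \in E_{n}$ which is regular at both points.
  The poles of $a$ avoid $\Phi_{i}$, so they are vertical for $F_{i}$.
  Hence $a \in F_{1} \cap F_{2} = k$, a contradiction.

  By partial fractions, every form in $\Omega_{E_{n}}$ is now exact modulo $\Lambda_{X}$.
  So $\omega_{1} + n\omega_{2}$ is exact modulo $\Lambda_{X}$.
  Using two values of $n$, we find $g_{i} \in K$ with $\omega_{i} \equiv dg_{i}$.
  By Fact~\ref{fact:irr}, the function $g_{i}$ has poles, and they are all vertical for $F_{i}$.
  Thus $g_{i} \in F_{i} \smin k$, which proves (1).

  In particular, $g_{1}$ and $g_{2}$ are algebraically independent.
  For all but finitely many $n$, the field $k(g_{1} + ng_{2})$ is a pencil by Fact~\ref{fact:bertini}, so the form $d(g_{1} + ng_{2})$ has irregularity $1$.
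  It is congruent to $\omega_{1} + n\omega_{2}$, and (2) follows from Lemma~\ref{lemma:unique-pencil}.
\end{proof}

\section{The proofs of the main theorems}

We begin with Theorem~\ref{maintheorem:general}(1).
Put $A := \Ocal(X)$, let $L$ be the function field of $Y$, and abbreviate $\alpha(f) := \alpha(\ebf(f))$.
Thus $\alpha : A \to \Ch(Y)$ is additive and vanishes on $k$.

\subsection{The action on pencils}
The first step uses only the inequality $h(\alpha\chi) \ge h(\chi)$.

\begin{proposition}\label{proposition:pencils}
  For every $f \in A \smin k$ there is a unique pencil $F_{f}$ on $Y$ such that $\alpha(P(f))$ lies in $F_{f}$ for all $P \in k[t]$.
  Moreover, $\irr(\alpha(P(f)))$ tends to infinity with $\deg P$.
\end{proposition}
\begin{proof}
  The character $\ebf(P(f))$ lies in the pencil of $f$ and has irregularity at least $\deg P$.
  By Lemma~\ref{lemma:lower-bound} and the assumption on $\alpha$, the number $h(\alpha(P(f)))$ tends to infinity with $\deg P$.
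  By Theorem~\ref{theorem:local}, the character $\alpha(P(f))$ lies in a pencil when $\deg P$ is large, and its irregularity tends to infinity.
  Choose $N$ such that this irregularity is defined and at least $2$ whenever $\deg P \ge N$.

  Let $P_{1}$ and $P_{2}$ have degree at least $N$.
  Then so does $P_{1} + nP_{2}$, for all but at most one $n \in \Zbb$.
  By Lemma~\ref{lemma:two-pencils}(2), the characters $\alpha(P_{1}(f))$ and $\alpha(P_{2}(f))$ must lie in the same pencil $F_{f}$.
  Every polynomial is a difference of two polynomials of degree at least $N$, and $\Ch_{F_{f}}(Y)$ is a group, so the assertion follows.
\end{proof}

From now on we assume that the image of $\alpha$ does not lie in a single pencil.
In other words, the pencils $F_{f}$ are not all equal.

\begin{proposition}\label{proposition:delta}
  For each $f \in A$ there is a unique exact form $\delta f \in dL$ which is congruent modulo $\Lambda_{Y}$ to the forms representing $\alpha(f)$.
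  The map $\delta$ is additive and vanishes on $k$.
  For $f \notin k$ and $P \in k[t]$ one has $\delta(P(f)) \in dF_{f}$, and $\irr(\delta(P(f)))$ tends to infinity with $\deg P$.
\end{proposition}
\begin{proof}
  Given $f \notin k$, choose $g \notin k$ with $F_{g} \ne F_{f}$.
  Let $P$ and $Q$ have large degree, and put $\chi_{1} := \alpha(P(f))$ and $\chi_{2} := \alpha(Q(g))$.
  Each character $\chi_{1} + n\chi_{2} = \alpha(P(f) + nQ(g))$ lies in a pencil, by Proposition~\ref{proposition:pencils}.
  So Lemma~\ref{lemma:two-pencils}(1) shows that the forms representing $\alpha(P(f))$ belong to $dF_{f} + \Lambda_{Y}$.
  By taking differences, this holds for all $P$.
  Uniqueness and additivity follow from $dL \cap \Lambda_{Y} = 0$.
  The last assertion follows from Proposition~\ref{proposition:pencils} and Lemma~\ref{lemma:unique-pencil}.
\end{proof}

\subsection{Compatibility with the ring structure}
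Call a pair $(f,g)$ in $A$ \emph{transverse} if $\delta f \wedge \delta g \ne 0$.
By Proposition~\ref{proposition:delta}, there is a transverse pair $(f_{0},g_{0})$.
For rational forms $\eta$ and $\xi \ne 0$, the solutions $w \in \Zbb f_{0} + \Zbb g_{0}$ of the equation $(\delta w + \eta) \wedge \xi = 0$ lie on a line.
So we can always choose $w$ to avoid finitely many such equations.
In particular, every element of $A$ is a sum of two elements on which $\delta$ is nonzero.

Suppose that $\delta f \ne 0$.
The forms $\delta f$ and $\delta(f^{2})$ both belong to $\Omega_{F_{f}}$, so there is a unique $\mu(f) \in L$ with
\begin{equation}\label{eqn:mu}
  \delta(f^{2}) = 2\mu(f) \cdot \delta f.
\end{equation}
Note that $\mu(-f) = -\mu(f)$.

\begin{lemma}\label{lemma:ring}
  The function $\mu$ extends to a ring homomorphism $\mu : A \to L$, and for all $f,g \in A$ one has
  \begin{equation}\label{eqn:leibniz}
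    \delta(fg) = \mu(f) \cdot \delta g + \mu(g) \cdot \delta f.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $(f,g)$ be transverse.
  Applying $\delta$ to $(f+g)^{2} + (f-g)^{2} = 2f^{2} + 2g^{2}$ gives
  \[ \mu(f+g) \cdot (\delta f + \delta g) + \mu(f-g) \cdot (\delta f - \delta g) = 2\mu(f) \cdot \delta f + 2\mu(g) \cdot \delta g. \]
  The forms $\delta f$ and $\delta g$ are linearly independent over $L$.
  Comparing their coefficients, we find $\mu(f+g) = \mu(f) + \mu(g)$.
  Applying $\delta$ to $2fg = (f+g)^{2} - f^{2} - g^{2}$ then gives~\eqref{eqn:leibniz} for this pair.

  Next, suppose that $f_{1} + \cdots + f_{m} = 0$ with all $\delta f_{i} \ne 0$.
  Choose $w$ such that each pair $(w + f_{1} + \cdots + f_{i-1},\, f_{i})$ is transverse.
  Then $\mu(w) = \mu(w + f_{1} + \cdots + f_{m}) = \mu(w) + \sum_{i} \mu(f_{i})$, so $\sum_{i}\mu(f_{i}) = 0$.
  Hence $\mu$ extends uniquely to an additive map on $A$.

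  Both sides of~\eqref{eqn:leibniz} are now biadditive.
  To prove it in general we may therefore assume $\delta f \ne 0$, and write $g = (g+w) - w$ with $(f,g+w)$ and $(f,w)$ transverse.

  Finally, expand $\delta(fg \cdot w) = \delta(f \cdot gw)$ using~\eqref{eqn:leibniz}.
  The result is
  \[ \big(\mu(fg) - \mu(f)\mu(g)\big) \cdot \delta w = \big(\mu(gw) - \mu(g)\mu(w)\big) \cdot \delta f. \]
  Choosing $w$ with $\delta w \notin L \cdot \delta f$, we get $\mu(fg) = \mu(f)\mu(g)$.
  Taking $f = 1$ in~\eqref{eqn:leibniz} gives $\mu(1) = 1$.
\end{proof}

\begin{lemma}\label{lemma:scalar}
  There is $c \in k'^{\times}$ such that $\delta f = c \cdot d\mu(f)$ for all $f \in A$.
  Moreover, $\mu(A) \subset \Ocal(Y)$ and $\mu^{-1}(k') = k$, and $\mu(f) \in F_{f}$ for $f \notin k$.
\end{lemma}
\begin{proof}
  Suppose that $\delta f \ne 0$.
  The forms $\delta f$ and $\delta(f^{2})$ are closed, so~\eqref{eqn:mu} gives $d\mu(f) \wedge \delta f = 0$.
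  Thus $d\mu(f) = a_{f} \cdot \delta f$ for some $a_{f} \in L$.
  For a transverse pair, additivity gives
  \[ a_{f+g} \cdot (\delta f + \delta g) = a_{f} \cdot \delta f + a_{g} \cdot \delta g, \]
  whence $a_{f} = a_{f+g} = a_{g}$.
  Any two elements on which $\delta$ is nonzero are transverse to a common third.
  So $a := a_{f}$ does not depend on $f$, and $d\mu(f) = a \cdot \delta f$ for all $f \in A$.
  Differentiating once more, we get $da \wedge \delta f_{0} = da \wedge \delta g_{0} = 0$.
  Hence $da = 0$, that is, $a \in k'$.

  By~\eqref{eqn:leibniz}, one has $\delta(f^{n}) = n\mu(f)^{n-1} \cdot \delta f$.
  If $f \notin k$ and $\mu(f) \in k'$, these forms have bounded irregularity, contrary to Proposition~\ref{proposition:delta}.
  So $\mu(f)$ is nonconstant whenever $f$ is.
  In particular $a \ne 0$, and we put $c := 1/a$.
  Since $\delta$ vanishes on $k$, we have $\mu(k) \subset k'$.
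  Since $\delta f \in dF_{f}$, we have $\mu(f) \in F_{f}$.

  The forms representing $\alpha(f)$ are not irregular along any prime divisor of $Y$.
  By Fact~\ref{fact:irr}(1), the function $\mu(f)$ has no poles on $Y$, so it is regular there.
\end{proof}

\subsection{The regular part}
Put $\beta(f) := \alpha(f) - \ebf(c \cdot \mu(f))$.
The map $\beta$ is additive and vanishes on $k$.
For $f \notin k$, the character $\beta(f)$ lies in the pencil of $\mu(f)$.
It is represented by a form in $\Lambda_{Y}$, so its irregularity is zero.

\begin{lemma}\label{lemma:regular}
  One has $\beta = 0$.
\end{lemma}
\begin{proof}
  Let $f \notin k$, and choose $g$ such that $(f,g)$ is transverse.
  The morphism $(\mu(f),\mu(g)) : Y \to \Abb^{2}$ is dominant, so its image contains the complement of a curve.
  It therefore meets every line whose direction is outside a finite set.
  By this and Fact~\ref{fact:bertini}, for all but finitely many $n \in \Zbb$ the function $z := \mu(f + ng)$ maps $Y$ onto $\Abb^{1}$, and $k'(z)$ is a pencil.

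  For such $n$, the characters of irregularity zero which lie in $k'(z)$ form a finite group.
  Indeed, each is represented by a form $\sum_{a \in k'} c_{a} \dlog(z-a)$, and is determined by the classes of the $c_{a}$ modulo $\Zbb$.
  If the fiber $z = a$ has a component of multiplicity $m_{a}$, then $m_{a}c_{a} \in \Zbb$ by \S\ref{subsec:characters}.
  Every fiber is nonempty, and all but finitely many are reduced, which proves the finiteness.

  The map $\beta$ sends the divisible group $\Qbb \cdot (f+ng)$ into this finite group, and hence kills it.
  Using two values of $n$, we conclude that $\beta(f) = 0$.
\end{proof}

This proves~\eqref{eqn:main}.
As for uniqueness, suppose that two pairs $(\mu_{1},c_{1})$ and $(\mu_{2},c_{2})$ define the same map on $\Ex(X)$.
Then $c_{1} \, d\mu_{1}(f) = c_{2} \, d\mu_{2}(f)$ for all $f$, and this form is nonzero for $f \notin k$.
Comparing the equations for $f$ and $f^{2}$ gives $\mu_{1}(f) = \mu_{2}(f)$ for all nonconstant $f$.
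Hence $\mu_{1} = \mu_{2}$ and $c_{1} = c_{2}$.
This argument only requires $\Ocal(X) \ne k$.
The proof of Theorem~\ref{maintheorem:general}(1) is complete.

\subsection{Isomorphisms}
Now let $\alpha$ be as in Theorem~\ref{maintheorem:general}(2).
We first show that $\alpha(\Ex(X))$ does not lie in a single pencil.
Suppose that it lies in $F$.

Let $f \in A \smin k$, and choose $g \in A$ algebraically independent of $f$.
By Fact~\ref{fact:bertini}, there is $n \in \Zbb$ such that $f_{1} := g + (n+1)f$ and $f_{2} := g + nf$ each generate a pencil.
Then $\irr(\ebf(f_{i})) = 1$, so $h(\ebf(f_{i})) \le b_{X} + 1$ by Theorem~\ref{theorem:local}.
Since $\alpha$ preserves $h$, Lemma~\ref{lemma:lower-bound} gives $\irr(\alpha(f_{i})) \le b_{X} + 1 + b_{F}$.
As $f = f_{1} - f_{2}$, we obtain
\[ \irr(\alpha(f)) \le 2 \cdot (b_{X} + 1 + b_{F}) \quad \text{for all } f \in A. \]
This contradicts Proposition~\ref{proposition:pencils}.

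Part (1) now provides the pair $(\mu,c)$.
The functions $\mu(f_{0})$ and $\mu(g_{0})$ are algebraically independent over $k'$, so the same reasoning applies to $\alpha^{-1}$ and provides a ring homomorphism $\mu' : \Ocal(Y) \to \Ocal(X)$.
By uniqueness, $\mu' \circ \mu$ and $\mu \circ \mu'$ are the identity maps.
This proves Theorem~\ref{maintheorem:general}(2).

\subsection{Rigidification}
We turn to Theorem~\ref{maintheorem:iom}.
An automorphism of $k$ preserves $h$ by transport of structure, and a scalar $c \in k^{\times}$ does so by Lemma~\ref{lemma:scaling}.
Both commute with pullback along $x$, $y$ and $xy$.
By Fact~\ref{fact:groups}, the homomorphism in the theorem is well defined.
It is injective by the uniqueness of $(\mu,c)$.

Let $(\alpha_{1},\alpha_{2}) \in \Aut^{m}(\Pi^{a}_{\Dscr})$.
By Theorem~\ref{maintheorem:general}(2), the map $\alpha_{2}$ is given by a pair $(\mu,c)$, where $\mu$ is an automorphism of the ring $k[x,y]$ which preserves $k$.
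After composing with an element of $k^{\times} \rtimes \Aut(k)$, we may assume that $\mu$ is $k$-linear and that $c = 1$.

Let $u$ be one of $x$, $y$, $xy$.
Then $\alpha_{2}$ maps $\ebf(k[u])$ onto itself, so $\mu$ restricts to an automorphism of $k[u]$.
Thus $\mu(u) = a_{u}u + b_{u}$ with $a_{u} \ne 0$, and
\[ \alpha_{1}(\ebf(P(t))) = \ebf(P(a_{u}t + b_{u})) \quad \text{for all } P \in k[t]. \]
By uniqueness, the pair $(a_{u},b_{u}) =: (a,b)$ does not depend on $u$.
The equation $\mu(x)\mu(y) = \mu(xy)$ now reads $(ax+b)(ay+b) = axy + b$, which forces $a = 1$ and $b = 0$.
So $\alpha_{1}$ and $\alpha_{2}$ are the identity maps, and surjectivity follows.

The last assertion of Theorem~\ref{maintheorem:iom} holds because $\Qbar^{\times}$ is divisible, while a profinite group has no nontrivial divisible subgroup.

\subsection{Conclusion}
Finally, we deduce the Main Theorem.
If $\Pi^{m}_{X} \cong \Pi^{m}_{Y}$, then Fact~\ref{fact:groups} and Theorem~\ref{maintheorem:general}(2) give $\Ocal(X) \cong \Ocal(Y)$, so the affine schemes $X$ and $Y$ are isomorphic.

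Conversely, suppose that the rings $\Ocal(X)$ and $\Ocal(Y)$ are isomorphic.
A nonconstant regular function $f$ omits only finitely many values, so $f - n$ is not a unit for some $n \in \Zbb$.
Hence $k$ is the largest subfield of either ring, and the isomorphism restricts to an automorphism of $k$.
It therefore induces an isomorphism $\Ch(X) \cong \Ch(Y)$ which preserves $h$.
By Fact~\ref{fact:groups}, the $k$-groups $\Pi^{m}_{X}$ and $\Pi^{m}_{Y}$ are isomorphic.

\begin{remark}
  The hypotheses of Theorem~\ref{maintheorem:general} cannot be dropped.
  For a curve $X = \Pbb^{1} \smin S$ with $S \ne \varnothing$, a character is determined by its polar parts and its residues modulo $\Zbb$, and $h(\chi) = |S| - 2 + \irr(\chi)$ for $\chi \ne 0$.
  So $\Pi^{m}_{X}$ depends only on $|S|$.
  For $|S| \ge 4$ this gives isomorphisms which preserve $h$ between the character groups of non-isomorphic curves.
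  Their images lie in a single pencil, and they are not of the form~\eqref{eqn:main}.
\end{remark}

\end{document}
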